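\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\ve}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\pa}{\partial}
\newcommand{\tA}{\tilde A}

\begin{document}
\title[L\"owner equation and the Zalcman conjecture]{L\"owner equation and the Zalcman conjecture for large indices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that there is an absolute constant $N$ such that the coefficients of every normalized univalent function in the disc satisfy $|a_ma_n-a_{m+n-1}|\le(m-1)(n-1)$ for all $m,n\ge N$. For $m=n$ this proves the Zalcman conjecture for all but finitely many $n$. The proof exploits the fact that a single driving point governs the velocities of all coefficients along a L\"owner chain. It also gives a stability estimate in the de Branges theorem which is uniform in the index.
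\end{abstract}
\maketitle

\section{Introduction}

The class $S$ consists of the functions $f(z)=z+a_2z^2+\ldots$ univalent in the unit disc. Around 1960 Zalcman conjectured that
\begin{align}\label{Z}
|a_n^2-a_{2n-1}|\le(n-1)^2,\qquad n\ge2,
\end{align}
for every $f\in S$. Equality holds for the Koebe function $K(z)=z/(1-z)^2$ and its rotations. The interest of \eqref{Z} is that it implies the Bieberbach conjecture $|a_n|\le n$ (see \cite{BT}), whereas the proof of the latter by de Branges \cite{deB} does not give \eqref{Z}. In 1999 Ma \cite{Ma2} proposed the \emph{generalized Zalcman conjecture}
\begin{align}\label{GZ}
|a_ma_n-a_{m+n-1}|\le(m-1)(n-1),\qquad m,n\ge2.
\end{align}

For $n=2$, inequality \eqref{Z} follows from the area theorem. Krushkal treated $n=3$ in \cite{Kr1} and $n=4,5,6$ in \cite{Kr2}. He has also announced a proof for all $n$ based on Teichm\"uller theory \cite{Kr3}, but later papers continue to regard the cases $n>6$ as open. We make no use of these three works. Inequality \eqref{Z} is known for starlike and typically real functions \cite{BT} and, for $n\ge4$, for close-to-convex functions \cite{Ma1}. Inequality \eqref{GZ} is known for starlike functions and for functions with real coefficients \cite{Ma2}. The result closest to ours is due to Efraimidis and Vukoti\'c \cite{EV}. They deduced from Hayman's regularity theorem that each \emph{fixed} $f\in S$ satisfies \eqref{GZ} once $m$ and $n$ exceed a threshold depending on $f$. This does not give the inequality on the whole of $S$ for any pair of indices.

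We remove the dependence on $f$.\footnote{The precise statements are Theorems \ref{stab} and \ref{main}.} \emph{There is an absolute constant $N$ such that \eqref{GZ} holds for all $f\in S$ and all $m,n\ge N$, with equality only for rotations of $K$.} In particular, the Zalcman conjecture is true for all sufficiently large $n$. We have not computed $N$, and we prove nothing about \eqref{GZ} when one of the indices is smaller than $N$. In this respect the paper falls short of the full conjectures.

The difficulty in \eqref{Z} is that it calls for a \emph{lower} bound: if $|a_n|$ is almost maximal, then $|a_{2n-1}|$ must be almost maximal too. We show that, for large $m$,
\begin{align}\label{ST}
1-\frac{|a_l|}{l}\le C\Bigl(1-\frac{|a_m|}{m}\Bigr),\qquad 2\le l\le2m,
\end{align}
with an absolute constant $C$, provided that $m$ is even or $l$ is odd. The same parity alternative occurs in Bombieri's local theorem \cite{Bo}, which compares $m-\re a_m$ with $2-\re a_2$ or $3-\re a_3$ near $K$ for a fixed $m$. Aharonov and Bshouty \cite{AB}, building on a note of Dong, used the method of de Branges for comparisons with the second coefficient. What we need is uniformity in $m$ and the range $l>m$.

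Our argument has a parallel in the view of the L\"owner equation developed by Takebe, Teo and Zabrodin \cite{TTZ}. They identify it with a one-variable reduction of the dispersionless Toda hierarchy: the velocities of all Grunsky coefficients are expressed through truncated series evaluated at one driving point. We use the analogous property of the logarithmic coefficients quantitatively. The remainder in the de Branges inequality is a weighted kinetic energy of the first $m$ logarithmic coefficients along a L\"owner chain. If it is small, the driving point is constrained, and then the next $m$ coefficients must move slowly as well. No theorem of \cite{TTZ} is needed, and the formulas of this type that we require are derived below.

Sections 2 and 3 collect the necessary identities. Section 4 proves a doubling inequality, Section 5 transfers the information from low to high indices, and Section 6 returns to the Taylor coefficients. The estimates of special functions are proved in the Appendix. We write $X\lesssim Y$ if $X\le CY$ with an absolute constant $C$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$.

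\section{L\"owner equation}

\subsection{Univalent functions and L\"owner chains}
We use the following classical facts \cite{Duren,Pom}. For $f\in S$ and $|z|=r<1$,
\begin{align}\label{growth}
|f(z)|\le K(r),\qquad \Bigl|\frac{zf'(z)}{f(z)}\Bigr|\le\frac{1+r}{1-r}=\frac{rK'(r)}{K(r)},
\end{align}
and, with $S_f$ denoting the Schwarzian derivative,
\begin{align}\label{schw}
\Bigl|(1-r^2)\frac{f''(r)}{f'(r)}-2r\Bigr|\le4,\qquad(1-r^2)^2|S_f(r)|\le6.
\end{align}
The de Branges theorem \cite{deB} states that $|a_n|\le n$, and that equality for some $n\ge2$ forces $f$ to be a rotation of $K$. Here a rotation of $f$ is $\bar\eta f(\eta z)$ with $|\eta|=1$. The left-hand side of \eqref{GZ} is invariant under rotations.

Let $S_0$ be the set of those $f\in S$ for which there is a family $f_t$, $t\ge0$, with $f_0=f$, $e^{-t}f_t\in S$ and
\begin{align}\label{Loewner}
\frac{\pa f_t(z)}{\pa t}=zf_t'(z)\,p(z,t),\qquad p(z,t)=\frac{1+\kappa(t)z}{1-\kappa(t)z},
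\end{align}
where $\kappa$ is continuous and $|\kappa|=1$. By L\"owner's theorem \cite{Lo,Duren}, $S_0$ is dense in $S$ for locally uniform convergence. The point $\bar\kappa(t)$ is the driving point of the chain.

\subsection{Velocities of the logarithmic coefficients}
Put
\begin{align*}
\log\frac{f_t(z)}{e^tz}=\sum_{k=1}^\infty c_k(t)z^k,\qquad Q=\frac{zf_t'}{f_t}=1+\sum_{k=1}^\infty kc_k(t)z^k .
\end{align*}
By \eqref{growth} and Cauchy's estimate, the $c_k(t)$ are uniformly bounded. This justifies the termwise operations below. Equation \eqref{Loewner} reads
\begin{align}\label{q}
q:=\sum_{k=1}^\infty\dot c_kz^k=pQ-1 .
\end{align}
Let $\xi_k=1+\sum_{j=1}^kjc_j\bar\kappa^j$ be the truncation of $Q$ evaluated at the driving point. Then
\begin{align}\label{xi}
kc_k=\kappa^k(\xi_k-\xi_{k-1}),\qquad\dot c_k=\kappa^k(\xi_k+\xi_{k-1}),
\end{align}
and therefore
\begin{equation}\label{rank}
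\begin{aligned}
\frac{d}{dt}\,k|c_k|^2&=2(|\xi_k|^2-|\xi_{k-1}|^2),\\
k^2|c_k|^2+|\dot c_k|^2&=2(|\xi_k|^2+|\xi_{k-1}|^2).
\end{aligned}
\end{equation}
The $\xi_k$ take the place of the characteristic speeds in \cite{TTZ}. For the logarithmic coefficients, these relations already appear in \cite{deB,FP}.

For any $f\in S$ we denote the coefficients of $\log(f(z)/z)$ by $c_k$. Their deviation from those of $K$ is measured by
\begin{align*}
d_k=c_k-\frac2k,\qquad\|d\|_M^2=\sum_{0<k<M}k|d_k|^2 .
\end{align*}

\section{Milin functionals and Weinstein functions}

The Milin functional and the Lebedev--Milin inequality \cite[Chapter 5]{Duren} are
\begin{align}\label{LM}
I_m=\sum_{0<k<m}(m-k)\Bigl(\frac4k-k|c_k|^2\Bigr),\qquad|a_m|\le m\exp\Bigl(-\frac{I_m}{4m}\Bigr).
\end{align}
We also need an Abel mean of the same expression. For $v>0$ define $w(v)\in(0,1)$ by $K(w(v))=v^2$, and set
\begin{align*}
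\ve(v)=\frac{1-w(v)}{1+w(v)}=\frac1{\sqrt{1+4v^2}},\qquad g_k(v)=\ve(v)w(v)^k .
\end{align*}
If $w=e^{-h}$, then $2\sinh(h/2)=1/v$. Hence $e^{-1/v}\le w\le v^2$. Also
\begin{align}\label{logder}
\frac{d\log w}{d\log v}=2\ve,\qquad\frac{d\log g_k}{d\log v}=2k\ve-1+\ve^2 .
\end{align}
For $f\in S$ and $\sigma>0$ put
\begin{align*}
A_f(\sigma)=\sum_{k=1}^\infty w(\sigma)^k\Bigl(\frac4k-k|c_k|^2\Bigr).
\end{align*}

From now on $s=e^{-t/2}$. The Weinstein functions are defined by
\begin{align}\label{defLa}
U_{m-1}\Bigl(1-2s^2\sin^2\frac\varphi2\Bigr)=\sum_{|k|<m}\La^m_{|k|}(t)e^{ik\varphi},
\end{align}
where $U_{m-1}(\cos\psi)=\sin m\psi/\sin\psi$, and $\La_k^m=0$ for $k\ge m$. The generating function of the Chebyshev polynomials gives, for $\rho=w(\sigma)$,
\begin{align}\label{gen}
\sum_m\La^m_k(t)\rho^m=K(\rho)\,g_k(\sigma s).
\end{align}
We use the known inequality $\La^m_k(t)\ge0$ for $t\ge0$. It is a case of the Askey--Gasper inequality \cite{AG}, and is proved in this form in \cite{Wein}, where the upper index is shifted by one.

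The next proposition is the identity behind the proofs of de Branges and Weinstein.

\begin{proposition}\label{ident}
Let $f\in S_0$, $t_0\ge0$ and $\tilde f=e^{-t_0}f_{t_0}$. Then
\begin{align}
A_{\tilde f}(\sigma e^{-t_0/2})&=\int_{t_0}^\infty\sum_{k\ge1}g_k(\sigma s)|\dot c_k|^2\,dt,\label{Aint}\\
I_m&=\int_0^\infty\sum_{k\ge1}\La^m_k(t)|\dot c_k|^2\,dt.\label{Iint}
\end{align}
\end{proposition}
\begin{proof}
Write $w=w(\sigma s)$ and $\ve=\ve(\sigma s)$, so that $\dot w=-\ve w$. Let $B(t)=\sum_{k\ge1}w^k(4/k-k|c_k(t)|^2)$ and $Y=\sum_{k\ge0}w^k|\xi_k|^2$. By \eqref{rank},
\begin{align*}
\dot B=-\frac{4\ve w}{1-w}+2\ve\bigl((1+w)Y-1\bigr)-\ve\sum_{k\ge1}w^k|\dot c_k|^2-2\bigl((1-w)Y-1\bigr).
\end{align*}
All terms except the third cancel. Since $B(\infty)=0$, we get \eqref{Aint}. Now take $t_0=0$ and multiply by $K(\rho)$. The left-hand side becomes $\sum I_m\rho^m$, and \eqref{gen} gives \eqref{Iint}.
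\end{proof}

In particular, $I_m\ge0$ and $A_f\ge0$ on $S$. We need to know the size of the weights $\La_k^m$, and not only their sign.

\begin{lemma}\label{W}
Let $m\ge2$ and $k\ge1$.
\begin{itemize}
\item[(i)] $\La^m_k(t)\lesssim m\,g_k(ms)$ for all $t\ge0$.
\item[(ii)] For every $\tau>0$ there is $L\ge1$ such that $\La^m_k(t)\ge m\,g_k(ms)/L$ whenever $m\ge L$, $t\ge\tau/m^2$ and $k\le3+ms/L$.
\item[(iii)] For $k<m$, $\La^m_k(0)$ equals $1$ if $m-k$ is odd and $0$ otherwise. There is an absolute $\tau_0\in(0,1]$ such that, for $0\le t\le\tau_0/m^2$,
$$\tfrac12\La^m_k(0)\le\La^m_k(t)\le\La^m_k(0)+Cm^2t,$$
and $\La^m_k(t)\ge m^2t/4$ if in addition $k\le m/2$.
\end{itemize}
\end{lemma}

The proof is given in the Appendix. Half of the weights vanish at $t=0$, which accounts for the parity condition in \eqref{ST}.

\section{Abel means and the maximum modulus}

For $f\in S$ let
\begin{align*}
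\delta_f(\sigma)=\log\frac{\sigma^2}{\max_{|z|=w(\sigma)}|f(z)|}.
\end{align*}
By \eqref{growth}, $\delta_f$ is nonnegative and nondecreasing in $\sigma$. Both $A_f$ and $\delta_f$ are invariant under rotations.

\subsection{Comparison of the two deficits}

\begin{proposition}\label{compare}
For $f\in S$ and $\sigma>0$,
\begin{align}\label{dA}
\min(\delta_f(\sigma),1)\le11A_f(\sigma),\qquad A_f(\sigma)\le4\delta_f(\sigma).
\end{align}
If the maximum of $|f|$ on $|z|=w(\sigma)$ is attained at $z=w(\sigma)$, then
\begin{align}\label{Baz}
A_f(\sigma)+\sum_{k\ge1}w(\sigma)^kk|d_k|^2=4\delta_f(\sigma).
\end{align}
\end{proposition}
\begin{proof}
Expanding $|d_k|^2$ shows that the left-hand side of \eqref{Baz} is $4\sum w(\sigma)^k(2/k-\re c_k)$. This gives \eqref{Baz} and the second inequality in \eqref{dA}.

It suffices to prove the first inequality for $f\in S_0$. Put $v=\sigma s$, $w=w(v)$, $\ve=\ve(v)$ and
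$$\delta(t)=\log\sigma^2-\log\max_{|z|=w}|f_t(z)|.$$
This function is locally Lipschitz and tends to $0$ as $t\to\infty$. Fix a time at which it is differentiable, and evaluate $p,q,Q$ at a point of maximum. The number $Q$ is real, and it is the slope of a supporting line to the convex function $\log r\mapsto\log\max_{|z|=r}|f_t|$ at $r=w$. By the maximum principle for $f_t(z)/z$ and by \eqref{growth}, $1\le Q\le1/\ve$. Equation \eqref{Loewner} and $\dot w=-\ve w$ give
$$-\dot\delta=Q(\re p-\ve).$$

The point $p$ lies on the circle with diameter $[\ve,1/\ve]$. Hence
$$|p-\ve|^2=(\ve^{-1}-\ve)(\re p-\ve),$$
and in particular $\dot\delta\le0$. The point $1/Q\in[\ve,1]$ lies between $\ve$ and the centre of this circle, so $|p-1/Q|\ge1/Q-\ve$. By \eqref{q},
$$|p-\ve|\le2|p-1/Q|=2|q|/Q.$$
Since $|q|^2\le\frac w{1-w}\sum w^k|\dot c_k|^2$, we obtain
\begin{align}\label{ddot}
-\dot\delta\le\frac{4\ve|q|^2}{(1-\ve^2)Q}\le\frac{1+w}{Q}\sum_kw^k|\dot c_k|^2\le\frac2{\ve Q}\sum_kg_k(v)|\dot c_k|^2 .
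\end{align}

Suppose that $\delta(t)\le1$. By \eqref{growth}, $\log\max|f_t|$ increases by at least $1$ between the radii $w(v/e)$ and $w(v)$. By \eqref{logder}, $\log(w(v)/w(v/e))\le2e\ve$. Convexity now gives $\ve Q\ge1/(2e)$. We integrate \eqref{ddot} over the half-line on which $\delta\le1$, and use \eqref{Aint} and $4e<11$.
\end{proof}

\begin{remark}
Identity \eqref{Baz} is the completion of the square familiar from Bazilevich's inequality \cite[Chapter 5]{Duren}. The first inequality in \eqref{dA} is a weak form of the inequality $2\delta_f\le A_f$ conjectured by Milin.
\end{remark}

\subsection{A doubling inequality}

\begin{proposition}\label{doubling}
For $f\in S$ and $\sigma,R\ge1$ we have $A_f(R\sigma)\lesssim R^4A_f(\sigma)$.
\end{proposition}
\begin{proof}
Since $1-w(v)=\sqrt{w(v)}/v$, the definition of $A_f$ gives
$$A_f(R\sigma)-A_f(\sigma)\le4\log\frac{1-w(\sigma)}{1-w(R\sigma)}\le4\log R.$$
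This settles the case $A_f(\sigma)\ge1/44$. Otherwise $\delta:=\delta_f(\sigma)\le11A_f(\sigma)<1/4$, and by \eqref{dA} it is enough to show that $\delta_f(R\sigma)\lesssim R^4\delta$.

We use a differential inequality along a hyperbolic geodesic, in the manner of Blatter \cite{Bl}. Rotate $f$ so that the maximum on $|z|=w(\sigma)$ is attained on the positive axis. Put $F(u)=f(\tanh u)$ and $\nu=F''/F'$. By \eqref{schw}, $|\nu|\le4$ and
$$|\nu'-\nu^2/2|=|(1-r^2)^2S_f(r)-2|\le8,\qquad r=\tanh u.$$
Thus $x=4-\re\nu$ is nonnegative and satisfies
\begin{align}\label{Ric}
x'\le8-\tfrac12(\re\nu)^2+\tfrac12(\im\nu)^2\le16-(\re\nu)^2\le8x .
\end{align}
Let $X(u)=\int_0^ux$. Then $|F'(u)|=e^{4u-X(u)}$, while $K(\tanh u)=(e^{4u}-1)/4$. Define $u_1,u_2$ by $e^{4u_1}=1+4\sigma^2$ and $e^{4u_2}=1+4R^2\sigma^2$, and put $u_0=u_1-1/5$. Note that $u_0>1/5$. We have
$$e^{-\delta}\le\int_0^{u_1}e^{4u-X(u)}du\Big/\int_0^{u_1}e^{4u}du .$$
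The interval $[u_0,u_1]$ carries more than half of the weight $e^{4u}$. Hence $1-e^{-X(u_0)}\le2\delta$, and so $X(u_0)\le4\delta$.

By \eqref{Ric}, $x(u)\le e^{8(u-u')}x(u')$ for $u'\le u$. We average over $u'\in[u_0-1/5,u_0]$ and integrate over $u\in[u_0,u_2]$. This gives
$$X(u_2)\lesssim e^{8(u_2-u_1)}X(u_0)\lesssim R^4\delta .$$
Finally, $|f(r)|/K(r)\ge|f'(r)|/K'(r)$ by \eqref{growth}, so $\delta_f(R\sigma)\le X(u_2)$.
\end{proof}

\section{From low indices to high indices}

In this section $f\in S_0$ and $m\ge4$. We split the chain at the time $t_0=\tau/m^2$. The absolute constant $\tau\le\tau_0/4$ will be fixed in Proposition \ref{layer}.

\subsection{The initial layer}
By \eqref{xi}, the deviations $d_k(t)=c_k(t)-2/k$ satisfy
\begin{align}\label{split}
\dot d_k=\dot c_k=\zeta_k+r_k,
\end{align}
where
\begin{align*}
\zeta_k=2(1+\kappa)(1+\kappa+\dots+\kappa^{k-1}),\qquad r_k=kd_k+2\sum_{0<j<k}jd_j\kappa^{k-j}.
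\end{align*}
The main terms $\zeta_k$ depend on the driving point alone, so they can be compared with each other. For $M\ge2$ and $\kappa=e^{i\theta}$, $|\theta|\le\pi$, put
\begin{align*}
h_M=\frac1M\sum_{\substack{0<k<M\\M-k\ \mathrm{odd}}}|\zeta_k|^2=4\cot^2\frac\theta2\,\Bigl(1-\frac{\sin M\theta}{M\sin\theta}\Bigr).
\end{align*}
The last bracket equals $M^{-1}\sum|1-\kappa^k|^2$, summed over the same $k$. It is therefore $\asymp M^2\theta^2$ for $|\theta|\le\pi/M$, and it lies in $[1/2,3/2]$ for $\pi/M\le|\theta|\le\pi/2$. Replacing $\theta$ by $\pi-\theta$, we see that for $|\theta|\ge\pi/2$ it is $\asymp1$ if $M$ is even, and $\asymp\min(1,M^2(\pi-|\theta|)^2)$ if $M$ is odd. Consequently, for $2\le l\le2m$,
\begin{gather}
h_l\lesssim h_m+|1+\kappa|^2,\qquad h_l\lesssim h_m\quad\text{if $m$ is even or $l$ is odd},\label{h1}\\
|1+\kappa|^4\lesssim h_M,\qquad|1+\kappa|^2\lesssim h_M\quad\text{if $M$ is even}.\label{h2}
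\end{gather}

\begin{proposition}\label{layer}
There is an absolute $\tau\in(0,\tau_0/4]$ for which the following holds. Put $\Theta=I_m/m+\|d(t_0)\|_{2m}^2$. If $2\le l\le2m$, and $m$ is even or $l$ is odd, then
\begin{align}\label{lay1}
\frac1l\int_0^{t_0}\sum_k\La^l_k|\dot c_k|^2dt\lesssim\Theta .
\end{align}
Without the parity assumption, \eqref{lay1} holds with $\Theta+I_n/n$ on the right, for any even $n$ with $2\le n\le m$. Moreover, there is a real $b$ with $|b|\le m^{-2}$ such that
\begin{align}\label{lay2}
d_k(0)=ib\bigl((-1)^k-1\bigr)+u_k,\qquad\|u\|_{2m}^2\lesssim\Theta .
\end{align}
\end{proposition}
\begin{proof}
Write $\|\cdot\|=\|\cdot\|_{2m}$ and $E(t)=\|d(t)\|$. By the Cauchy--Schwarz inequality, $|r_k|\le2kE$ for $k<2m$, and so $\|r\|\le4m^2E$. Set
$$J=\int_0^{t_0}\bigl(h_m+m^2t|1+\kappa|^2\bigr)dt .$$
Until $\tau$ is fixed, all implied constants are independent of it.

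By \eqref{h1},
$$G:=\sum_{k<2m}|\zeta_k|^2=2mh_{2m}+(2m-1)h_{2m-1}\lesssim m(h_m+|1+\kappa|^2).$$
Hence
\begin{align}\label{tG}
\int_0^{t_0}t\|\zeta\|^2dt\le2m\int_0^{t_0}tG\,dt\lesssim J .
\end{align}
We apply Gronwall's inequality to \eqref{split} on $[t,t_0]$, and then the Cauchy--Schwarz inequality:
$$E(t)^2\lesssim E(t_0)^2+\Bigl(\int_t^{t_0}\|\zeta\|\Bigr)^2\lesssim E(t_0)^2+J\log\frac{t_0}t .$$
Integration gives
\begin{align}\label{E2}
m^2\int_0^{t_0}E^2dt\lesssim\tau\bigl(E(t_0)^2+J\bigr).
\end{align}

Next, \eqref{h2} with the largest even $M\le m/2$ gives $\sum_{k\le m/2}|\zeta_k|^2\gtrsim m|1+\kappa|^2$. By Lemma \ref{W}(iii) and \eqref{split},
$$m\bigl(h_m+m^2t|1+\kappa|^2\bigr)\lesssim\sum_k\La^m_k|\zeta_k|^2\lesssim\sum_k\La^m_k|\dot c_k|^2+m^3E^2 .$$
By \eqref{Iint} and \eqref{E2}, $J\le CI_m/m+C\tau(E(t_0)^2+J)$. We now fix $\tau$ so that $C\tau\le1/2$. Then
\begin{align}\label{JE}
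J+m^2\int_0^{t_0}E^2dt\lesssim\Theta .
\end{align}

For $l\le2m$, Lemma \ref{W}(iii) gives
$$\frac1l\sum_k\La^l_k|\dot c_k|^2\lesssim h_l+ltG+l^2E^2 .$$
Together with \eqref{h1}, \eqref{tG} and \eqref{JE}, this proves \eqref{lay1}. Without the parity assumption we must add $\int_0^{t_0}|1+\kappa|^2dt$. For even $n\le m$, \eqref{h2} and Lemma \ref{W}(iii) bound this integral by a constant times
$$\int_0^{t_0}h_n\,dt\lesssim\frac{I_n}n+n^2\int_0^{t_0}E^2dt\lesssim\frac{I_n}n+\Theta .$$

To prove \eqref{lay2}, observe that, with $\zeta_0=0$,
$$\zeta_k=\kappa\zeta_{k-1}+2(1+\kappa)=\kappa\zeta_{k-1}+|1+\kappa|^2+2i\im\kappa .$$
Using this for odd $k$, we write $\zeta_k=i(1-(-1)^k)\im\kappa+\tilde\zeta_k$, where
$$\sum_{k<2m}|\tilde\zeta_k|^2\lesssim m\bigl(h_{2m-1}+|1+\kappa|^4\bigr)\lesssim mh_m .$$
Take $b=\int_0^{t_0}\im\kappa\,dt$ and $u=d(t_0)-\int_0^{t_0}(\tilde\zeta+r)\,dt$. By \eqref{JE},
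\[
\|u\|^2\lesssim E(t_0)^2+t_0\int_0^{t_0}(m^2h_m+m^4E^2)\,dt\lesssim\Theta .\qedhere
\]
\end{proof}

\subsection{The rest of the chain}
Let $\tilde f=e^{-t_0}f_{t_0}$ and $s_0=e^{-t_0/2}\ge1/2$. By \eqref{Aint},
\begin{align}\label{tA}
\tA(\sigma):=A_{\tilde f}(\sigma s_0)=\int_{t_0}^\infty\sum_kg_k(\sigma s)|\dot c_k|^2dt .
\end{align}
This quantity involves all the velocities. It is nevertheless controlled by $I_m$, which involves only those with $k<m$.

\begin{proposition}\label{bulk}
There is an absolute $m_1$ such that $\tA(2m)\lesssim I_m/m$ for $m\ge m_1$.
\end{proposition}
\begin{proof}
Take $L$ from Lemma \ref{W}(ii). Since $\tau$ has been fixed, $L$ is an absolute constant. Let $R\ge1$ and $m\ge12LR$, and put $\sigma_1=m/(6L)$, $\sigma_2=\sigma_1/R$. We divide the pairs $(k,t)$ with $t\ge t_0$ into two sets.

If $k\ve(\sigma_1s)\le3$, then $k\le3(1+2\sigma_1s)=3+ms/L$. By \eqref{logder}, $vg_k(v)$ increases with $v$. Hence
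$$g_k(\sigma_2s)\le6LR\,g_k(ms)\le6L^2R\,\La^m_k(t)/m .$$

If $k\ve(\sigma_1s)>3$, then $d\log g_k/d\log v\ge5$ for $v\le\sigma_1s$, because $\ve$ is decreasing. Hence $g_k(\sigma_2s)\le R^{-5}g_k(\sigma_1s)$.

We insert these bounds in \eqref{tA}. Since $\sigma_2s_0\ge1$, Proposition \ref{doubling} applies, and
$$\tA(\sigma_2)\le6L^2R\,\frac{I_m}m+R^{-5}\tA(\sigma_1)\le6L^2R\,\frac{I_m}m+\frac CR\tA(\sigma_2).$$
Fix $R\ge2C$. Then $\tA(\sigma_2)\lesssim I_m/m$, and a second application of Proposition \ref{doubling} finishes the proof.
\end{proof}

\subsection{Stability of the Milin functionals}

\begin{proposition}\label{Milin}
There is an absolute $x_1>0$ with the following property. Let $f\in S$, $m\ge m_1$, $I_m/m<x_1$ and $2\le l\le2m$. Then
\begin{align}
\frac{I_l}l&\lesssim\frac{I_m}m&&\text{if $m$ is even or $l$ is odd},\label{M1}\\
\frac{I_l}l&\lesssim\frac{I_m}m+\frac{I_n}n&&\text{for every even $n$, $2\le n\le m$}.\label{M2}
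\end{align}
Moreover, for some rotation of $f$ and some real $b$ with $|b|\le m^{-2}$,
\begin{align}\label{M3}
d_k=ib(-1)^k+u_k,\qquad\|u\|_{2m}^2\lesssim\frac{I_m}m+b^2 .
\end{align}
\end{proposition}
\begin{proof}
Let first $f\in S_0$. For small $x_1$, Propositions \ref{bulk} and \ref{compare} give $\delta_{\tilde f}(2ms_0)\lesssim I_m/m$. Since $\delta_{\tilde f}$ is nondecreasing, Lemma \ref{W}(i) and \eqref{dA} yield
$$\frac1l\int_{t_0}^\infty\sum_k\La^l_k|\dot c_k|^2dt\lesssim\tA(l)\le4\delta_{\tilde f}(ls_0)\lesssim\frac{I_m}m .$$
Rotate the whole chain so that \eqref{Baz} applies to $\tilde f$ with $\sigma=2ms_0$. As $w(2ms_0)^{2m}\ge e^{-2}$, we get $\|d(t_0)\|_{2m}^2\lesssim I_m/m$. Thus $\Theta\lesssim I_m/m$ in Proposition \ref{layer}, and \eqref{M1}, \eqref{M2} follow from \eqref{Iint}.

Now rotate once more, by $\eta=e^{ib/2}$ with $b$ from \eqref{lay2}. The new deviations are
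$$\frac2k(e^{ikb/2}-1)+e^{ikb/2}d_k(0)=ib(-1)^k+e^{ikb/2}u_k+O(kb^2).$$
The norm $\|\cdot\|_{2m}$ of the last term is $\lesssim m^2b^2\le|b|$. This gives \eqref{M3}.

All the inequalities involve finitely many coefficients, and the rotation and $b$ range over compact sets. So they extend from $S_0$ to $S$ by density.
\end{proof}

\section{Taylor coefficients and the Zalcman functional}

\subsection{Exponentiation}
Put $\chi_l=\sum_{k<l}(1-k/l)d_k$. Substituting $c_k=2/k+d_k$ in the definition of $I_l$, we find
\begin{align}\label{chi}
\re\chi_l=-\frac{I_l}{4l}-\frac14\sum_{k<l}\Bigl(1-\frac kl\Bigr)k|d_k|^2 .
\end{align}

\begin{lemma}\label{expo}
Let $l\ge2$, and suppose that $d_k=ib(-1)^k+u_k$ for $k<l$, where $b$ is real, $|b|\le1/l$ and $\|u\|_l\le1$. Then
$$a_l=le^{\chi_l}\bigl(1+O(\|u\|_l^2+\sqrt l\,b^2)\bigr)$$
with an absolute implied constant.
\end{lemma}
\begin{proof}
Let $V(z)=\sum_{k<l}d_kz^k-\chi_l$. Then $a_le^{-\chi_l}$ is the coefficient of $z^{l-1}$ in $e^V/(1-z)^2$. The same coefficient of $(1+V)/(1-z)^2$ equals $l$, by the definition of $\chi_l$. Therefore
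\begin{align}\label{Cauchy}
|a_le^{-\chi_l}-l|\lesssim\int_{|z|=e^{-1/l}}\frac{|V|^2e^{|V|}}{|1-z|^2}\,|dz| .
\end{align}
On this circle $|1\pm z|\ge1/(2l)$. Put $T=l|1-z|$. Since $|z^k-1|\le\min(2,kT/l)$, we have
$$\sum_{k<l}\frac{|z^k-1+k/l|^2}k\lesssim\log(2+T).$$
We estimate the contribution of $u$ to $V$ by the Cauchy--Schwarz inequality. The contribution of $b$ consists of a geometric sum and an alternating sum with decreasing terms. This gives
$$|V|\lesssim\|u\|_l\sqrt{\log(2+T)}+\frac{|b|}{|1+z|}.$$
In particular, $e^{|V|}\lesssim\sqrt T\lesssim\sqrt l$. So the integral in \eqref{Cauchy} is at most a constant times
\[
l^2\|u\|_l^2\int\frac{\log(2+T)}{T^{3/2}}|dz|+\sqrt l\,b^2\int\frac{|dz|}{|1-z^2|^2}\lesssim l\|u\|_l^2+l^{3/2}b^2 .\qedhere
\]
\end{proof}

Taking $b=0$, we obtain, whenever $\|d\|_l$ is smaller than an absolute constant,
\begin{align}\label{al}
a_l=l\exp\bigl(\chi_l+O(\|d\|_l^2)\bigr),\qquad1-\frac{|a_l|}l\lesssim\frac{I_l}l+\|d\|_l^2 .
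\end{align}

\subsection{Uniform stability in the de Branges theorem}

\begin{theorem}\label{stab}
There are absolute constants $m_0$, $x_0>0$ and $C$ such that the following holds for $f\in S$ and $m\ge m_0$.
\begin{itemize}
\item[(a)] If $|a_m|=me^{-x}$ with $x\le x_0$, then some rotation of $f$ satisfies $\sum_{k<2m}k|c_k-2/k|^2\le Cx$.
\item[(b)] If $2\le l\le2m$, and $m$ is even or $l$ is odd, then \eqref{ST} holds.
\end{itemize}
\end{theorem}
\begin{proof}
(a) By \eqref{LM}, $I_m/m\le4x$. Hence, for small $x_0$, some rotation satisfies \eqref{M3} with $\|u\|_{2m}^2\lesssim x+b^2$. It remains to bound $b$. We use \eqref{chi}, $I_m\ge0$ and $|d_k|^2\ge b^2/2-|u_k|^2$, which give
$$\re\chi_m\le-\frac{m^2-1}{48}b^2+\frac14\|u\|_m^2 .$$
For small $x_0$ and large $m_0$, Lemma \ref{expo} applies with $l=m$. It yields
$$-x=\log\frac{|a_m|}m\le-\frac{m^2-1}{48}b^2+C\bigl(x+\sqrt m\,b^2\bigr).$$
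For large $m_0$ this implies $m^2b^2\lesssim x$. Hence $\|d\|_{2m}^2\le4m^2b^2+2\|u\|_{2m}^2\lesssim x$.

(b) If $|a_m|<me^{-x_0}$, the right-hand side of \eqref{ST} is at least $1$ for large $C$. Otherwise combine (a), \eqref{M1} and \eqref{al}.
\end{proof}

\begin{remark}
Some bound on $l/m$ is necessary in (b). The function $z/(1-2z\cos\theta+z^2)\in S$ has $a_l=\sin l\theta/\sin\theta$. As $\theta\to0$, the ratio of $1-|a_l|/l$ to $1-|a_m|/m$ tends to $(l^2-1)/(m^2-1)$.
\end{remark}

\subsection{The generalized Zalcman inequality}

\begin{theorem}\label{main}
There is an absolute constant $N$ such that
$$|a_ma_n-a_{m+n-1}|\le(m-1)(n-1)$$
for all $f\in S$ and all $m,n\ge N$. Equality holds if and only if $f$ is a rotation of the Koebe function.
\end{theorem}
\begin{proof}
Rotations of $K$ give equality. Let $m\ge n\ge N$ and $l=m+n-1$, so that $m\le l<2m$ and $(m-1)(n-1)=mn-l$. Assume that
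\begin{align}\label{contra}
|a_ma_n-a_l|\ge mn-l .
\end{align}
We must show that $f$ is a rotation of $K$.

Since $|a_l|\le l$, the number $P=|a_ma_n|$ satisfies $P\ge mn-2l\ge mn(1-4/n)$. Write $P=mne^{-x}$. For $N\ge20$ we have $0\le x\le5/n$ and $P\ge2l$. By the de Branges theorem, $|a_m|\ge me^{-x}$ and $|a_n|\ge ne^{-x}$. By \eqref{LM}, both $I_m/m$ and $I_n/n$ are at most $4x$.

For large $N$, Proposition \ref{Milin} and Theorem \ref{stab}(a) apply. If $m$ is odd and $l$ is even, then $n$ is even. So either \eqref{M1} or \eqref{M2} gives $I_l/l\lesssim x$. After a rotation we also have $\|d\|_{2m}^2\lesssim x$. By \eqref{al},
\begin{align}\label{lower}
|a_l|\ge l-Cmx .
\end{align}

Next we compare the arguments. By the Cauchy--Schwarz inequality,
$$|\chi_l-\chi_m|\le\sum_{k<l}\frac km|d_k|\lesssim\sqrt x,\qquad|\chi_n|\le\sum_{k<n}|d_k|\lesssim\sqrt{x\log n}.$$
By \eqref{al}, the quotient $a_ma_n/a_l$ has an argument $\omega=\im(\chi_m+\chi_n-\chi_l)+O(x)$. Thus $\omega^2\lesssim x\log n$. Now
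$$|a_ma_n-a_l|^2=(P-|a_l|)^2+2P|a_l|(1-\cos\omega)\le(P-|a_l|)^2+Pl\omega^2,$$
and $P-|a_l|\ge P/2$. Using \eqref{lower} and $P\le mn(1-x/2)$, we obtain
$$|a_ma_n-a_l|\le P-|a_l|+l\omega^2\le mn-l-mx\Bigl(\frac n2-C\log n\Bigr).$$
For large $N$ the last bracket is positive, and \eqref{contra} forces $x=0$. Then $|a_n|=n$, so $f$ is a rotation of $K$.
\end{proof}

\appendix
\section{Estimates of the Weinstein functions}

Here we prove Lemma \ref{W}. Put $v=ms$ and $c=\sqrt{1-s^2}$. For $0\le\varphi\le\pi$ define $\psi\in[0,\pi]$ by $\sin(\psi/2)=s\sin(\varphi/2)$. By \eqref{defLa},
\begin{align}\label{Mehler}
\La^m_k=\frac1\pi\int_0^\pi\frac{\sin m\psi}{\sin\psi}\cos k\varphi\,d\varphi .
\end{align}
We have $\cos^2(\psi/2)=c^2+s^2\cos^2(\varphi/2)$ and
\begin{align}\label{psi}
\psi'=\frac{s\cos(\varphi/2)}{\cos(\psi/2)},\qquad\psi''=-\frac{sc^2\sin(\varphi/2)}{2\cos^3(\psi/2)},\qquad\psi'\sin\psi=s^2\sin\varphi .
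\end{align}

\subsection{The upper bound}
We first show that
\begin{align}\label{1s}
\La^m_k\lesssim1/s .
\end{align}
By positivity and \eqref{Mehler},
$$\La^m_k\le\La^m_k+\La^m_{k+1}=\frac1{\pi s}\int_0^\pi\alpha(\varphi)\sin(m\psi)\cos\bigl((k+\tfrac12)\varphi\bigr)d\varphi,$$
where $\alpha=\psi'/(s\sin(\varphi/2))$ is decreasing and $0\le\alpha\le\pi/\varphi$. It is therefore enough to bound $\int_0^{\pi/2}\alpha\sin\Phi\,d\varphi$ for $\Phi=m\psi\pm(k+\frac12)\varphi$.

We use the dyadic argument of Stein and Wainger for oscillatory singular integrals. Put $\nu=|\Phi'(0)|$ and $\mu=msc^2$. Then $\Phi(0)=0$, and $-\Phi''\asymp\mu\varphi$ on $[0,\pi/2]$. Divide $(0,\pi/2]$ into dyadic intervals $[y,2y]$, and let $C_1$ be a large absolute constant. The integral over $[y,2y]$ is
\begin{itemize}
\item $O((\mu y^3)^{-1/2})$ if $\mu y^3\ge1$, by van der Corput's second derivative test \cite[Chapter VIII]{Stein};
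\item $O((\nu y)^{-1})$ if $\mu y^3<1$ and $\nu y\ge C_1$, by the first derivative test;
\item $O(\nu y+\mu y^3)$ in the remaining case, because $|\sin\Phi|\le|\Phi|$.
\end{itemize}
In each case the sum over the intervals is bounded by geometric series. This proves \eqref{1s}.

Now take $\varphi=ih$ in \eqref{defLa}. By positivity,
\begin{align}\label{imag}
\La^m_k\le e^{-kh}\frac{\sinh m\lambda}{\sinh\lambda},\qquad\text{where}\quad\sinh\frac\lambda2=s\sinh\frac h2 .
\end{align}
If $v\le1$, choose $e^{-h}=w(v)$. Then $\lambda\le1/m$, so $\La^m_k\le em\,w(v)^k\lesssim mg_k(v)$.

If $v\ge1$, then $mg_k(v)\gtrsim s^{-1}e^{-k/v}$. For $k\le3v$ we use \eqref{1s}. For $k>3v$ we take $h=2$ in \eqref{imag}. Then $\lambda\le3s$ and $\sinh\lambda\ge s$, so $\La^m_k\le s^{-1}e^{3v-2k}\le s^{-1}e^{-k}$. This proves (i).

\subsection{The lower bound}
Suppose that (ii) fails for some $\tau$. Then there is a sequence of quadruples $(L,m,k,t)$ with $L,m\to\infty$, $t\ge\tau/m^2$, $k\le3+v/L$ and
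\begin{align}\label{fail}
\La^m_k(t)/(mg_k(v))\to0 .
\end{align}
Passing to a subsequence, we may assume that $v$ has a finite limit or tends to infinity.

\subsubsection{Bounded $v$}
We may assume that $k\le3$ is fixed. As a polynomial in $v$, the function $\La^m_k/m$ is divisible by $v^{2k}$. By \eqref{defLa}, it converges locally uniformly in $v\in\mathbb C$ to
$$\frac1\pi\int_0^\pi\frac{\sin(2v\sin(\varphi/2))}{2v\sin(\varphi/2)}\cos k\varphi\,d\varphi=\int_0^1J_k\bigl(v\sqrt{1-y^2}\bigr)^2dy .$$
The equality follows from two classical formulas for Bessel functions \cite{Wat}:
$$\frac{\sin a}a=\int_0^1J_0\bigl(a\sqrt{1-y^2}\bigr)dy,\qquad J_0\Bigl(2a\sin\frac\varphi2\Bigr)=\sum_{k\in\mathbb Z}J_k(a)^2e^{ik\varphi}.$$
Hence $\La^m_k/(mv^{2k})$ converges locally uniformly to a function which is strictly positive on $[0,\infty)$. Since $g_k(v)\le v^{2k}$, this contradicts \eqref{fail}.

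\subsubsection{Unbounded $v$}
Now $k/v\to0$ and $mg_k(v)\le1/(2s)$. It suffices to show that $\liminf s\La^m_k>0$. Since $t\ge\tau/m^2$, we may assume that $mc\to\beta\in(0,\infty]$, and also that the parity of $m-k$ is fixed. Fix $R\ge2$ and define $\varphi_0$ by
$$\cos\frac{\varphi_0}2=\begin{cases}c/R,&\text{if }\beta=\infty,\\R/m,&\text{if }\beta<\infty.\end{cases}$$
We multiply the integral in \eqref{Mehler} by $s$ and split it at $R/v$ and $\varphi_0$.

On $[0,R/v]$, the substitution $\varphi=y/v$ gives the limit $\int_0^R\frac{\sin y}ydy$.

On $[R/v,\varphi_0]$, formula \eqref{psi} shows that $m\psi'/v$ is bounded below by a positive number depending only on $R$ and $\beta$. So $k/(m\psi')\to0$ uniformly. We integrate by parts with the phases $\Phi=m\psi\pm k\varphi$. By \eqref{psi},
$$\frac s{\Phi'\sin\psi}=\frac1{v\sin\varphi}\Bigl(1\pm\frac k{m\psi'}\Bigr)^{-1}.$$
The first factor has two intervals of monotonicity, and the second is monotone and bounded. If $\beta=\infty$, then $v\sin\varphi_0\ge msc/R\to\infty$, because $msc\ge\min(ms,mc)/\sqrt2$. If $\beta<\infty$, then $s\to1$ and $v\sin\varphi_0\to2R$. Hence this part is $O(1/R)$ for all large $m$.

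On $[\varphi_0,\pi]$, suppose first that $\beta=\infty$. The interval has length $O(c/R)$, and $\sin\psi\ge sc$ on it. So this part is $O(1/R)$. If $\beta<\infty$, substitute $\varphi=\pi-2y/m$. Then $m(\pi-\psi)\to2\sqrt{\beta^2+y^2}$ and $k/m\to0$, so this part tends to
$$(-1)^{m-k-1}\int_0^R\frac{\sin\bigl(2\sqrt{\beta^2+y^2}\bigr)}{\sqrt{\beta^2+y^2}}\,dy .$$
As $R\to\infty$, the last integral tends to $\frac\pi2J_0(2\beta)$, by the Mehler--Sonine formula $J_0(a)=\frac2\pi\int_0^\infty\sin(a\cosh y)\,dy$ \cite{Wat}.

Letting $R\to\infty$, we conclude that $2s\La^m_k$ tends to $1$ if $\beta=\infty$, and to $1\pm J_0(2\beta)$ otherwise. Since $|J_0(2\beta)|<1$ for $\beta>0$, the limit is positive. This proves (ii).

\subsection{Small times}
At $t=0$ the left-hand side of \eqref{defLa} is $\sin m\varphi/\sin\varphi$, which gives the values $\La^m_k(0)$. Its $t$-derivative at $t=0$ is $(1-\cos\varphi)U_{m-1}'(\cos\varphi)$. The frequencies $k$ with $m-k$ even come only from the term
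$$U_{m-1}'=2\sum_{0<j<m,\ m-j\ \mathrm{odd}}jU_{j-1}.$$
Hence $\dot\La^m_k(0)=(m^2-k^2)/2$ for such $k<m$.

The function $\La^m_k$ is a polynomial in $e^{-t}$ of degree less than $m$. By \eqref{1s}, it is bounded by an absolute constant for $e^{-t}\in[1/2,1]$. Markov's inequality gives $|\dot\La^m_k|\lesssim m^2$ and $|\ddot\La^m_k|\lesssim m^4$ for $0\le t\le\log2$. Let $t\le\tau_0/m^2$ with $\tau_0$ small. The first bound gives $\La^m_k(t)\le\La^m_k(0)+Cm^2t$, and also $\La^m_k(t)\ge1/2\ge m^2t/4$ if $m-k$ is odd. If $m-k$ is even and $k\le m/2$, the second bound gives $\La^m_k(t)\ge\frac38m^2t-Cm^4t^2\ge m^2t/4$. This proves (iii).

\end{document}
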